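\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rL}{\rho_L}
\newcommand{\rR}{\rho_R}
\newcommand{\rb}{\bar\rho}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sh}{\mathsf{h}}
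\newcommand{\ym}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\title[Stationary large deviations of open exclusion in higher dimensions]{The Derrida--Lebowitz--Speer large deviation principle for\\ open asymmetric exclusion processes in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exclusion process in a bounded convex domain of $\RR^d$, $d\geq2$, with an arbitrary finite-range jump kernel of nonzero drift, in contact with reservoirs whose density varies along the boundary. In the fan region we prove that the stationary density profile satisfies a large deviation principle, and we compute the rate function. It is the integral, over all chords of the domain parallel to the drift, of the one-dimensional functional of Derrida, Lebowitz and Speer. Earlier derivations of that functional from a particle system rely on the matrix product ansatz, and are confined to nearest-neighbor jumps on an interval. Our proof uses no integrability. It combines time reversal, couplings, and two estimates which bypass the microscopic boundary layers.
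\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
In equilibrium, the probability of an atypical density profile is governed by the free energy. For a system driven out of equilibrium by reservoirs, the corresponding object is the large deviation rate function of the stationary measure. Computing it is a basic problem of non-equilibrium statistical mechanics; see the review \cite{Der07}. It is typically non-local, and it is explicitly known in few cases.

The best known asymmetric example is the open asymmetric simple exclusion process (ASEP) on an interval. Its rate function was found by Derrida, Lebowitz and Speer \cite{DLS02,DLS03}. The large deviation principle (LDP) was proved by Bryc and Zatitskii \cite{BZ24} for totally asymmetric jumps, and by Hegde and Yang \cite{HY24} for general asymmetry in the fan region. The answer depends on the jump rates only through the two reservoir densities, which suggests that it describes much more than one solvable model. All these works, however, start from the matrix product ansatz \cite{DEHP93}, for which no analogue is known in dimension two or more.

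In this paper we determine the rate function in the fan region in every dimension $d\geq2$. We allow any finite-range jump kernel with nonzero drift, any bounded convex domain, and reservoir densities which vary along the boundary. The result is a dimension reduction: on the large deviation scale, the chords of the domain parallel to the drift behave like independent copies of the one-dimensional open ASEP. To our knowledge, this is the first explicit non-local rate function for the stationary measure of a boundary driven lattice gas in dimension greater than one. The fan condition is necessary for this dimension reduction (Remark \ref{rmk:shock}).

\subsection{Definition of the model}
Fix $d\geq2$ and the following data:
\begin{enumerate}
\item[$\bullet$] a bounded open convex set $\Omega\subset\RR^d$;
\item[$\bullet$] a finitely supported kernel $p:\ZZ^d\to[0,\infty)$ with $p(0)=0$, whose support generates $\ZZ^d$ as a group, and whose drift $v:=\sum_z zp(z)$ is nonzero;
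\item[$\bullet$] a Lipschitz function $\varrho$ from $\RR^d$ to a compact subset of $(0,1)$.
\end{enumerate}
By a time change we assume $|v|=1$. The direction of $v$ may be irrational. The totally asymmetric process with jumps $e_1,\dots,e_d$ is one example.

Let $\Lambda_N:=\{i\in\ZZ^d:i/N\in\Omega\}$. Each site $i\notin\Lambda_N$ is a reservoir of density $\varrho(i/N)$. For $\eta\in\{0,1\}^{\Lambda_N}$ put $\bar\eta(i)=\eta(i)$ on $\Lambda_N$ and $\bar\eta(i)=\varrho(i/N)$ elsewhere. The open exclusion process has generator
\[
\mathcal{L}_NF(\eta)=\sum_{i,j\in\ZZ^d}p(j-i)\,\bar\eta(i)\,(1-\bar\eta(j))\left(F(\eta^{i\to j})-F(\eta)\right),
\]
where $\eta^{i\to j}$ is obtained by emptying $i$ if $i\in\Lambda_N$ and filling $j$ if $j\in\Lambda_N$. These are the reservoirs of Liggett \cite{Lig75} and Bahadoran \cite{Bah12}. On an interval with nearest-neighbor jumps they give the open ASEP under Liggett's condition. The empty configuration is accessible from every other one, so there is a unique stationary measure $\mu_N$.

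Let $D$ be the orthogonal projection of $\Omega$ onto $v^\perp$. Above each $y\in D$ lies a \emph{chord} $\{e(y)+xv:0<x<\ell(y)\}$ of $\Omega$. By convexity, $e$ and $\ell$ are locally Lipschitz on $D$. We write $(y,x)$ for the point $e(y)+xv$. In these coordinates Lebesgue measure is $\mathrm{d}y\dd x$ and $v\cdot\nabla=\partial_x$. The reservoir densities at the two ends of a chord are
\[
\rL(y):=\varrho(y,0),\qquad \rR(y):=\varrho(y,\ell(y)).
\]
We say that the system is in the \emph{fan region} if
\begin{equation}\label{eq:fan}
\rL(y)\geq\rR(y)\quad\text{for all }y\in D.
\end{equation}
This holds, for instance, if $v\cdot\nabla\varrho\leq0$. Different chords may lie in the low density, high density and maximal current phases.

Let $\cM$ be the set of measurable functions $\Omega\to[0,1]$ with the weak topology of $L^2(\Omega)$. It is compact and metrizable. The \emph{empirical density} of $\eta$ is the element $\pi_N(w):=\eta(\lfloor Nw\rfloor)$ of $\cM$, where $\eta$ is extended by zero.

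\subsection{The large deviation principle}
Throughout the paper we write
\[
f(u):=u(1-u),\qquad H(u\mid r):=u\log\frac ur+(1-u)\log\frac{1-u}{1-r}.
\]

\begin{definition}\label{def:DLS}
Let $\ell>0$ and $1>\rL\geq\rR>0$, and let $\rb$ be the point of $[\rR,\rL]$ closest to $1/2$. The Derrida--Lebowitz--Speer functional of a measurable $\rho:[0,\ell]\to[0,1]$ is
\begin{equation}\label{eq:DLS}
I_\ell^{\rL,\rR}(\rho):=\sup_{R}\int_0^\ell\left(H(\rho(x)\mid R(x))+\log\frac{f(R(x))}{f(\rb)}\right)\dd x,
\end{equation}
where the supremum is over non-increasing functions $R:[0,\ell]\to[\rR,\rL]$.
\end{definition}

For $\ell=1$ this is the rate function of \cite{DLS03} and of the main theorem of \cite{HY24}. The latter is written in terms of the height profile and of $G_*=1-R$ for the optimal $R$. We now state our main theorem.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:fan}. Under $\mu_N$, the empirical densities satisfy the large deviation principle in $\cM$ at speed $N^d$, with the good convex rate function
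\begin{equation}\label{eq:rate}
I(\rho):=\int_D I_{\ell(y)}^{\rL(y),\rR(y)}\big(\rho(y,\cdot)\big)\dd y.
\end{equation}
That is, for every closed $C\subset\cM$ and every open $U\subset\cM$,
\[
\limsup_{N\to\infty}\frac1{N^d}\log\mu_N(\pi_N\in C)\leq-\inf_CI,\qquad
\liminf_{N\to\infty}\frac1{N^d}\log\mu_N(\pi_N\in U)\geq-\inf_UI.
\]
\end{theorem}

For arbitrary reservoirs, the formula remains valid on the chords which satisfy the fan condition.

\begin{corollary}\label{cor:local}
Let $\varrho$ be arbitrary, and let $D_0\subset D$ be an open set on which $\rL\geq\rR$. Let $\Omega_0$ be the union of the chords above $D_0$. Under $\mu_N$, the restriction of $\pi_N$ to $\Omega_0$ satisfies the large deviation principle at speed $N^d$, with the rate function \eqref{eq:rate} in which $D$ is replaced by $D_0$.
\end{corollary}

\begin{remark}
The rate function depends on $p$ only through the direction of its drift. Its only zero is the profile $\rb(y)$, so Theorem \ref{thm:main} contains the hydrostatic limit. It differs from the local equilibrium entropy. For example, if $\rR\leq\min(u,1-u)$ and $\rL\geq\max(u,1-u)$ on $D$, then the constant profile $u$ costs $2|\Omega|H(u\mid1/2)$. This is exactly twice its cost under the product measure with the same typical profile.
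\end{remark}

\begin{remark}\label{rmk:shock}
Suppose that $\rL<\rR$ on some chord, and hence on an open set of chords. On such a chord, the functional of \cite{DLS03} at a constant profile $u$ equals, up to an additive constant,
\[
\ell\min_{r\in\{\rL,\rR\}}\big(H(u\mid r)+\log f(r)\big).
\]
This has a concave corner at some $u_*\in(0,1)$. Profiles which alternate between $u_*-\ep$ and $u_*+\ep$ across thin bundles of chords converge weakly to $u_*$, and their limiting cost is strictly smaller. So the integral over chords is not lower semicontinuous, and cannot be a rate function. Thus for $d\geq2$ the chord formula holds if and only if \eqref{eq:fan} does. We do not determine the rate function on chords in the shock region.
\end{remark}

\subsection{Related works}
The derivations in \cite{DLS02,DLS03}, and in \cite{ED04} for weak asymmetry, use the matrix product ansatz. The proofs in \cite{BZ24,HY24} use two-layer representations of the same stationary measure. Gabrielli and Iacovissi \cite{GI26} study large deviations of matrix product measures, and Schmid and Yang \cite{SY26} give sharp approximations of the stationary open ASEP. These works are one-dimensional. We use none of their results.

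For diffusive systems there is a dynamical approach, in which the stationary rate function is the quasi-potential of a path-space LDP; see \cite{BDGJL03,BG04}. Farfan \cite{Far09} carried this out in every dimension. For $d\geq2$ it leaves the rate function as a variational problem over trajectories. For asymmetric systems in one dimension, the path-space theory is due to Jensen and Varadhan \cite{Jen00,Var04} and to Quastel and Tsai \cite{QT21}, and boundary costs were proposed by Bodineau and Derrida \cite{BD06}.

The works closest in spirit to ours are by Bahadoran \cite{Bah10} and by Bertini, Gabrielli and Landim \cite{BGL09}. They recover \eqref{eq:DLS} from one-dimensional macroscopic variational problems: the first from the action of \cite{Jen00,Var04,BD06}, and the second from the weakly asymmetric quasi-potential in a strong field. Two ideas that we use come from these papers and from \cite{BDGJL03}. The optimal fluctuation is the time reversal of a solution of the hydrodynamic equation, and along it the auxiliary profile $R$ solves that equation as well.

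Hydrodynamic limits of attractive systems in $\ZZ^d$ were proved by Rezakhanlou \cite{Rez91}. Bahadoran \cite{Bah12} extended them to open domains, and obtained hydrostatic limits for slabs and their perturbations. Sections \ref{sec:local} and \ref{sec:chords} adapt their method, and the coupling argument of \cite{Lig76}, to tilted laws.

\subsection{Method of proof}
We first show that the process forgets its initial condition with an arbitrarily large exponential rate. We may therefore replace $\mu_N$ by the law, at a large macroscopic time, of the process started from the product measure with profile $\rb$. Time reversal expresses this law through an exponential moment of the boundary currents of the \emph{backward} process, whose kernel is $p(-\cdot)$.

There are two difficulties. First, the drift does nothing to damp oscillations of the density across chords, so the density is not strongly compact on the large deviation scale. Second, there are microscopic boundary layers of unknown structure, and they contribute at the leading order $N^d$.

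For the upper bound we compare with product measures whose profiles decrease along chords. Since $f$ is concave, oscillations then have a favorable sign. The boundary currents are monotone in the initial configuration, so their worst case is a packed layer at one end of the chords and an empty layer at the other. Such a layer melts by a rarefaction wave which moves away from the boundary, and a second time reversal evaluates its exponential moment. This gives the key estimate, Proposition \ref{prop:boundary}.

For the lower bound we reverse a typical backward trajectory started from the target profile. This has the optimal cost provided the reservoirs are changed in a suitable time-dependent way. We cannot afford to pay for that change by an entropy estimate. Instead we run the true process with the same tilted clocks. We show that the resulting second class particles cannot cross certain level curves of the height function, and have left the system by the final time.

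\subsection*{Outline of the rest of the paper}
Section \ref{sec:tools} treats time reversal, local equilibrium and loss of memory. The finite-time upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:proof} deduces Theorem \ref{thm:main} and Corollary \ref{cor:local}. We assume \eqref{eq:fan} until the proof of the corollary.

\section{Time reversal, local equilibrium and loss of memory}\label{sec:tools}
Write $\chi(r):=\log\frac{r}{1-r}$ and $\sr:=\chi^{-1}$, and note that $\chi'=1/f$. For a continuous profile $\rho$, let $\nu_\rho$ be the product measure with densities $\rho(i/N)$. For a function $g$ on $\RR^d$ put
\[
\langle g,\eta\rangle:=\sum_{i\in\Lambda_N}g(i/N)\eta(i),\qquad Z(g):=\prod_{i\in\Lambda_N}\big(1+e^{g(i/N)}\big),
\]
so that $\nu_{\sr(g)}(\eta)=e^{\langle g,\eta\rangle}/Z(g)$.

\subsection{Graphical construction and time reversal}\label{sec:reversal}
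From now on time is sped up by $N$. We allow time-dependent reservoir densities $\sr(g(t,i/N))$, where the \emph{potential} $g$ is a bounded Lipschitz function on $[0,T]\times\RR^d$. The original process has potential $\chi(\varrho)$. We call the process \emph{forward} if its kernel is $p$ and \emph{backward} if its kernel is $p(-\cdot)$. We set $\sigma=1$ and $\sigma=-1$ in the two cases.

Each ordered pair $(i,j)$ carries a Poisson clock of rate $Np(\sigma(j-i))$, and each ring carries an independent uniform mark. At a ring, a reservoir site counts as occupied if the mark is below its density, and a particle jumps from $i$ to $j$ if $i$ is occupied and $j$ is empty. A \emph{boundary ring} is one at which exactly one of $i,j$ lies in $\Lambda_N$. Their number in $[0,T]$ is Poisson with mean $O(N^d)$. Processes with the same kernel are always coupled by using the same clocks and marks. If they also have the same potential, this coupling preserves order and does not increase Hamming distance.

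Exchanging particles with holes and reflecting space preserves the kernel, and exchanges $\rL$ with $1-\rR$. We refer to this as \emph{symmetry}.

For a trajectory $(\eta_t)_{t\in[0,T]}$, evaluate $g$ at the time and the rescaled site of a jump, and define
\begin{align*}
B[g]&:=\sum_{\text{jumps }i\to j,\ j\notin\Lambda_N}g(t,j/N)-\sum_{\text{jumps }i\to j,\ i\notin\Lambda_N}g(t,i/N),\\
Y[g]&:=\int_0^T\langle\partial_tg,\eta_t\rangle\dd t+\sum_{\text{jumps }i\to j}\big(g(t,j/N)-g(t,i/N)\big).
\end{align*}
With $g_t=g(t,\cdot)$, we have
\begin{equation}\label{eq:balance}
B[g]=\langle g_0,\eta_0\rangle-\langle g_T,\eta_T\rangle+Y[g].
\end{equation}
The next lemma is an instance of the Gallavotti--Cohen symmetry; see \cite{LS99}.

\begin{lemma}\label{lem:reversal}
Let $\hE_\eta$ refer to the backward process with potential $g$, and $\EE_\eta$ to the forward process with potential $g(T-t,\cdot)$. For every non-negative functional $F$ of the trajectory,
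\[
\sum_\eta\EE_\eta\big[F((\eta_{T-t})_t)\big]=e^{-\kappa_N[g]}\sum_\eta\hE_\eta\big[F((\eta_t)_t)\,e^{B[g]}\big],
\]
where $\kappa_N[g]$ is a constant satisfying
\begin{equation}\label{eq:kappa}
\lim_{N\to\infty}N^{-d}\kappa_N[g]=\int_0^T\!\!\int_D\big(\sr(g(t,y,0))-\sr(g(t,y,\ell(y)))\big)\dd y\dd t.
\end{equation}
\end{lemma}

\begin{proof}
Consider the ratio of the rate of a forward jump to the rate of the opposite backward jump. It is $1$ in the bulk, $e^{g}$ if the backward jump is an exit, and $e^{-g}$ if it is an entry. The total forward rate minus the total backward rate is $N\sum p(j-i)(\bar\eta(i)-\bar\eta(j))$, where the sum is over pairs meeting $\Lambda_N$. The coefficient of $\eta(i)$ vanishes for each $i\in\Lambda_N$. So this difference is deterministic, and we let $\kappa_N[g]$ be its time integral. This proves the identity.

We may replace $\eta(i)$ by $\sr(g(t,i/N))$ in the sum. For smooth $g$ it then becomes a Riemann sum for $-\int\partial_x\sr(g)$, which gives \eqref{eq:kappa}. Since $|\kappa_N[g]-\kappa_N[g']|\leq CN^d\|g-g'\|_\infty$, the general case follows.
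\end{proof}

\begin{remark}\label{rmk:negligible}
If $X$ is a sum of finitely many variables $B[g]$ and $Y[g']$, then $\max_\eta\EE_\eta e^{2X}\leq e^{CN^d}$ for either process. By the Cauchy--Schwarz inequality, an event of probability at most $e^{-MN^d}$ contributes at most $e^{(C-M)N^d/2}$ to $\EE_\eta e^X$. We may therefore discard such events when $M$ can be taken arbitrarily large. In particular, we may assume that there are at most $C(M)N^d$ boundary rings. A uniformly small change of the weight in $B[\cdot]$ then has a small effect on the exponential scale.
\end{remark}

\subsection{Local equilibrium on the large deviation scale}\label{sec:local}
Let $\eta,\eta'$ be two coupled processes with the same kernel and possibly different potentials. Let $\PP$ be the joint law of the clocks, the marks, and the initial configurations, the last being independent of the rest. We write $\Ent$ for relative entropy.

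The set of sites with $\eta>\eta'$ can increase in size only at a boundary ring where the reservoir site is occupied for $\eta$ and empty for $\eta'$. Let $C[\varphi]$ be the sum of $\varphi$ over these rings, evaluated at the time and the rescaled reservoir site.

\begin{lemma}\label{lem:local}
Suppose $\Ent(\QQ_N\mid\PP)=O(N^d)$. Along a subsequence there are probability measures $\ym_{t,w}(\mathrm{d}u,\mathrm{d}u')$ on $[0,1]^2$, measurable in $(t,w)\in[0,T]\times\Omega$, such that the following hold.
\begin{enumerate}
\item[(1)] For Lipschitz $g$, the functional $Y[g]$ of $\eta$ satisfies
\[
N^{-d}\,\EE_{\QQ_N}Y[g]\longrightarrow\iiint\big(u\,\partial_tg+\sigma f(u)\,\partial_xg\big)\dd\ym_{t,w}\dd w\dd t.
\]
\item[(2)] For Lipschitz $\varphi\geq0$,
\begin{multline}\label{eq:pair}
\limsup_{N\to\infty} N^{-d}\,\EE_{\QQ_N}\Big[\langle\varphi_T,(\eta_T-\eta'_T)^+\rangle-\langle\varphi_0,(\eta_0-\eta_0')^+\rangle-C[\varphi]\Big]\\
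\leq\iiint(u-u')^+\big(\partial_t\varphi+\sigma(1-u-u')\,\partial_x\varphi\big)\dd\ym_{t,w}\dd w\dd t.
\end{multline}
\end{enumerate}
The two marginals of $\ym_{t,w}$ are the limiting laws of the densities of $\eta$ and $\eta'$ in large microscopic boxes near $(t,w)$. We call them the Young measures of $\eta$ and $\eta'$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\mathsf{M}$ be a $\PP$-compensated sum over the rings, with predictable summands bounded by $c$. The total intensity is $O(N^{d+1})$, so $\log\EE e^{a\mathsf{M}}\leq Ca^2c^2N^{d+1}$ for $|a|c\leq1$. The entropy inequality with $a=\pm N^{-1/2}/c$ gives
\begin{equation}\label{eq:mart}
|\EE_{\QQ_N}\mathsf{M}|\leq CcN^{d+1/2}.
\end{equation}

\noindent\textbf{Step 2.} Choose $(t,i)$ uniformly in $[0,T]\times\Lambda_N$. Consider the joint law under $\QQ_N$ of $(t,i/N)$ and of the pair $(\eta_t,\eta'_t)$ seen from $i$. Take a subsequential limit, and let $\lambda_{t,w}$ be the conditional law of the pair given $(t,w)$. It is translation invariant for almost every $(t,w)$.

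Apply \eqref{eq:mart} to the Dynkin martingale of $\sum_i\varphi(t,i/N)F(\eta_t(i+\cdot),\eta'_t(i+\cdot))$, where $F$ is local and $\varphi\in C_c^1((0,T)\times\Omega)$. After division by $N^{d+1}$ only the generator term survives. Hence almost every $\lambda=\lambda_{t,w}$ is stationary for the coupled process on $\ZZ^d$.

Each marginal of $\lambda$ is a mixture of Bernoulli measures, by the usual entropy argument (cf.\ \cite{KL99}). Indeed, let $\lambda_n$ be its restriction to a cube of side $n$, and let $\eta^{ij}$ be $\eta$ with the values at $i$ and $j$ exchanged. The entropy of $\lambda_n$ is constant in time, which gives
\[
\sum_{i,j\text{ in the cube}}p(j-i)\sum_\eta\Big(\sqrt{\lambda_n(\eta^{ij})}-\sqrt{\lambda_n(\eta)}\Big)^2=O(n^{d-1}).
\]
By convexity, each inner sum dominates the corresponding sum for any smaller cube containing $i$ and $j$. Letting $n\to\infty$ and using translation invariance, the marginal is invariant under $\eta\mapsto\eta^{ij}$ whenever $p(j-i)>0$. Since $\supp p$ generates $\ZZ^d$, it is exchangeable.

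Let $u,u'$ be the almost sure densities of $\eta,\eta'$ under $\lambda$, and let $\ym_{t,w}$ be their joint law. We claim that, $\lambda$-almost surely,
\begin{equation}\label{eq:ordered}
\eta\geq\eta'\ \text{ on }\{u\geq u'\},\qquad \eta\leq\eta'\ \text{ on }\{u\leq u'\}.
\end{equation}
The density of discrepancies is constant in time, so opposite discrepancies annihilate at rate zero. Fix a jump $z$ of positive rate and a segment $\{i,i+z,\dots,i+kz\}$. With positive probability, the only clocks affecting the segment in a unit of time are those along it, and they pack both configurations against its end. The two are then ordered on the segment. So the segment almost surely did not contain discrepancies of both signs. Now $u$ and $u'$ are also the densities along every line $i+\ZZ z$. If $\eta(i)>\eta'(i)$, that line has no discrepancy of the other sign, and by the ergodic theorem it has a positive density of discrepancies of this sign. Hence $u>u'$. This and the symmetric statement prove \eqref{eq:ordered}.

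\noindent\textbf{Step 3.} Assume first that $g$ and $\varphi$ are smooth. Part (1) follows from \eqref{eq:mart} with $c=O(1/N)$, since $\eta(i)(1-\eta(j))$ has spatial average $f(u)$.

For part (2), decompose the change of $\langle\varphi_t,(\eta_t-\eta'_t)^+\rangle$. Annihilations and removals decrease it. Creations contribute at most $C[\varphi]$, up to $O(1/N)$ per boundary ring. Each displacement of a discrepancy contributes $O(1/N)$, so by \eqref{eq:mart} we may replace the sum of these by its compensator. By \eqref{eq:ordered}, the discrepancies have density $(u-u')^+$ and mean current
\[
\sigma v\,\one_{u>u'}(f(u)-f(u'))=\sigma v\,(u-u')^+(1-u-u').
\]
This gives \eqref{eq:pair}. Finally, the expected number of boundary rings under $\QQ_N$ is $O(N^d)$ by the entropy inequality. In view of \eqref{eq:balance}, the left sides in (1) and (2) are continuous in the supremum norm of $g$ and $\varphi$, uniformly in $N$. The Lipschitz case follows by mollification.
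\end{proof}

\begin{corollary}\label{cor:bulk}
For Lipschitz $g$ put
\[
\cY_\sigma[g]:=\int_0^T\!\!\int_\Omega\max_{u\in[0,1]}\big(u\,\partial_tg+\sigma f(u)\,\partial_xg\big)\dd w\dd t.
\]
For any potential, any $\ep,M>0$, and all large $N$, we have $Y[g]\leq N^d(\cY_\sigma[g]+\ep)$ with probability at least $1-e^{-MN^d}$, uniformly in the initial configuration.
\end{corollary}

\begin{proof}
Otherwise, condition on the complementary event along a subsequence. The conditional laws have entropy at most $MN^d$, and they contradict Lemma \ref{lem:local}(1).
\end{proof}

The results so far hold, with the same proofs, on the subdomains $\{(y,x):y\in D',\ 0<x<\ell_0\}$, where $D'$ is open and convex with closure in $D$. We will use this in Section \ref{sec:boundary proof}.

\subsection{Conservation laws on the chords}\label{sec:chords}
On a given chord, write $\alpha(t)=\sr(g(t,y,0))$ and $\beta(t)=\sr(g(t,y,\ell))$ for the reservoir densities of a process with potential $g$.

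\begin{lemma}\label{lem:kruzhkov}
Suppose $\Ent(\QQ_N\mid\PP)=o(N^d)$, and let $\ym$ be a Young measure of $\eta$. For almost every $y\in D$ there is $M<\infty$ such that, for all $c\in[0,1]$, both signs, and all Lipschitz $\varphi\geq0$ on $[0,T]\times[0,\ell]$,
\begin{multline}\label{eq:kruzhkov}
\int_0^T\!\!\int_0^\ell\!\!\int(u-c)^\pm\big(\partial_t\varphi+\sigma(1-u-c)\,\partial_x\varphi\big)\dd\ym_{t,y,x}\dd x\dd t+\int_0^\ell m^\pm(x)\,\varphi(0,x)\dd x\\
+M\int_0^T\big((\alpha-c)^\pm\varphi(t,0)+(\beta-c)^\pm\varphi(t,\ell)\big)\dd t\geq0,
\end{multline}
with $m^\pm=1$. If $\QQ_N=\PP$ and $\eta_0$ has law $\nu_\rho$, one can take $m^\pm=(\rho(y,\cdot)-c)^\pm$.
\end{lemma}

\begin{proof}
For rational $c\in(0,1)$ let $\eta'$ have all reservoir densities equal to $c$, and start it from its stationary measure $\nu_c$. In the second case couple the initial configurations monotonically, site by site. Under $\PP$ each $\eta'_t$ has law $\nu_c$. By the entropy inequality, the Young measure of $\eta'$ under $\QQ_N$ is therefore $\delta_c$. Similarly $\EE_{\QQ_N}C[\varphi]=\EE_\PP C[\varphi]+o(N^d)$, because $C[\varphi]$ is a Poisson sum of total intensity $O(N^d)$. Above a compact subset of $D$ the two parts of $\partial\Omega$ are Lipschitz graphs. For $\varphi$ supported there, $N^{-d}\EE_\PP C[\varphi]$ is thus asymptotically at most the $y$-integral of the last term of \eqref{eq:kruzhkov}.

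Apply \eqref{eq:pair} to $(\eta,\eta')$ and to $(\eta',\eta)$, with test functions $\varphi_1(y)\varphi_2(t,x/\ell(y))$, where $\varphi_1\geq0$ has compact support in $D$. No derivative of $\varphi_1$ appears. So \eqref{eq:kruzhkov} holds for almost every $y$, simultaneously for a countable dense family of $(c,\varphi_2)$. The lemma follows by approximation.
\end{proof}

We use the following standard uniqueness theorem for measure-valued solutions, in one space dimension only.

\begin{theorem}[cf.\ \cite{BLN79,Sze89,Ott96,Vov02}]\label{thm:pde}
Let $\rho_0:[0,\ell]\to[0,1]$ and $\alpha,\beta:[0,T]\to[0,1]$ be Lipschitz. Suppose a measurable family of probability measures $\ym_{t,x}$ on $[0,1]$ satisfies \eqref{eq:kruzhkov} with $\sigma=-1$ and $m^\pm=(\rho_0-c)^\pm$. Then $\ym_{t,x}=\delta_{\rho(t,x)}$ almost everywhere, where $\rho$ is the unique entropy solution of
\begin{equation}\label{eq:burgers}
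\partial_t\rho-\partial_xf(\rho)=0,\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
with boundary data $\alpha,\beta$ in the sense of Bardos, le Roux and N\'ed\'elec. This solution has bounded variation and is continuous in $t$ with values in $L^1$. For almost every $t$ with $\alpha(t)\geq1/2$, its trace satisfies
\begin{equation}\label{eq:BLN}
\rho(t,0)=\alpha(t)\quad\text{or}\quad\rho(t,0)\leq1-\alpha(t).
\end{equation}
The symmetric statement holds at $x=\ell$.
\end{theorem}

\begin{corollary}\label{cor:hydro}
Start the backward process with potential $g$ from $\nu_\rho$, where $\rho$ is continuous on $\Omega$ and Lipschitz on each chord. Let $\rho(t,y,x)$ solve \eqref{eq:burgers} on each chord. Then the Young measure is $\delta_{\rho(t,y,x)}$, the mean empirical density at time $T$ converges weakly to $\rho(T,\cdot)$, and
\[
N^{-d}\,\hE B[g]\longrightarrow\int_D\int_0^T\big(g(t,y,0)f(\rho(t,y,0))-g(t,y,\ell)f(\rho(t,y,\ell))\big)\dd t\dd y.
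\]
\end{corollary}

\begin{proof}
The first claim combines Lemma \ref{lem:kruzhkov} and Theorem \ref{thm:pde}. The second follows from \eqref{eq:balance} and Lemma \ref{lem:local}(1) for test functions with compact support in $\Omega$. The same two statements applied to $g$, and an integration by parts on each chord, give the third.
\end{proof}

\subsection{Loss of memory}
\begin{proposition}\label{prop:memory}
For all $\ep,M>0$ there is $T_0$ such that the following holds for $T\geq T_0$ and all large $N$. With probability at least $1-e^{-MN^d}$, any two coupled copies of the original process differ at no more than $\ep N^d$ sites at time $T$.
\end{proposition}

\begin{proof}
It suffices to consider the copies $\eta\geq\eta'$ started from the full and the empty configuration. It also suffices to find one $T$ and one $M>0$ for which the bound holds. Indeed, we may then restart these two copies on consecutive time intervals, and one success among these independent trials is enough.

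Fix $T$ and suppose that no $M>0$ works. Conditioning on failure gives, along a subsequence, laws $\QQ_N$ of entropy $o(N^d)$ under which $\eta_t$ and $\eta'_t$ differ at more than $\ep N^d$ sites for all $t\leq T$. Let $\ym$ be the Young measure of either copy. On a chord, put $\bar\ym:=T^{-1}\iint\ym_{t,y,x}\dd x\dd t$.

Apply \eqref{eq:kruzhkov} with the plus sign, $c=c_0:=\max(\rR,1/2)$ and $\varphi=x$. Both boundary terms vanish. Since $u+c_0-1\geq u-c_0$, we get
\[
\int\big((u-c_0)^+\big)^2\dd\bar\ym\leq\ell^2/T.
\]
If $\rL\geq1/2$ then $c_0=\rb$. Otherwise $c_0=1/2$ and $\rb=\rL$. In that case take also $c=\rb$ and $\varphi=\ell-x$. Since $1-u-\rb=(u-\rb)+(1-2u)$, we get
\[
\int\big((u-\rb)^+\big)^2\dd\bar\ym\leq\frac{\ell^2}T+2\int(u-1/2)^+\dd\bar\ym\leq CT^{-1/2}.
\]
By symmetry the same bounds hold for $(u-\rb)^-$. So $\int|u-\rb|\dd\bar\ym\leq CT^{-1/4}$ for both copies, with $C$ depending only on $\Omega$. As the copies are ordered, integration over $y$ gives $\ep\leq CT^{-1/4}$. This is false for large $T$.
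\end{proof}

Let $\mu_{N,T}$ be the law at time $T$ of the original process started from $\nu_{\rb}$. The next two sections estimate $\mu_{N,T}$.

\section{The upper bound}\label{sec:upper}
In Section \ref{sec:levels} we rewrite the rate function. In Section \ref{sec:key} we state the key boundary estimate and deduce a pointwise bound on $\mu_{N,T}$. The estimate is proved in Section \ref{sec:boundary proof}.

\subsection{The rate function in terms of level sets}\label{sec:levels}
Let $\Psi$ be the set of Lipschitz functions $\psi:[0,1]\times v^\perp\times\RR\to[0,1]$ such that $\psi(r,y,z)$ is non-increasing in $z$, equals $1$ for $z\leq0$, and equals $0$ for $z\geq1$. Put
\[
\cS(\rho):=\int_\Omega H(\rho\mid\rb),\qquad
\cN_\psi(\rho):=\int_\Omega\int_{\rR}^{\rL}\big(1-r-\rho(y,x)\big)\big(\psi(r,y,x/\ell)-\one_{r<1/2}\big)\frac{\mathrm{d}r}{f(r)}\dd x\dd y.
\]

\begin{lemma}\label{lem:levels}
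On each chord,
\begin{equation}\label{eq:levels}
I_\ell^{\rL,\rR}(\rho)=\int_0^\ell H(\rho\mid\rb)+\int_{\rb}^{\rL}\Big(\max_X\int_0^X(1-r-\rho)\Big)\frac{\mathrm{d}r}{f(r)}+\int_{\rR}^{\rb}\Big(\max_X\int_X^\ell(\rho+r-1)\Big)\frac{\mathrm{d}r}{f(r)},
\end{equation}
where $X$ ranges over $[0,\ell]$. Moreover $I=\cS+\sup_{\psi\in\Psi}\cN_\psi$. In particular $I$ is bounded, convex, lower semicontinuous on $\cM$, and continuous in the $L^1$ norm.
\end{lemma}

\begin{proof}
The derivative of $H(u\mid r)+\log f(r)$ in $r$ is $(1-r-u)/f(r)$. So the integrand in \eqref{eq:DLS} equals
\[
H(\rho\mid\rb)+\int_{\rR}^{\rL}(1-r-\rho)\big(\one_{r<R(x)}-\one_{r<1/2}\big)\frac{\mathrm{d}r}{f(r)}.
\]
The set $\{R>r\}$ is an interval from $0$ to some $X(r)$, and the only constraint is that $X$ be non-increasing. The largest maximizer of $X\mapsto\int_0^X(1-r-\rho)$ satisfies this constraint. This proves \eqref{eq:levels}.

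Each $\psi(r,y,\cdot)$ is a mixture of indicators of half-lines, so $\cS+\cN_\psi\leq I$. For the converse, project $X(r,y)/\ell(y)$ onto $[\ep,1-\ep]$, mollify the corresponding indicator in $(r,y,z)$, and let $\ep\to0$. The last assertions hold because the $\cN_\psi$ are affine with uniformly bounded coefficients.
\end{proof}

\subsection{An estimate for the boundary currents}\label{sec:key}
\begin{proposition}\label{prop:boundary}
Let $\theta_L,\theta_R$ be Lipschitz functions with compact support in $[0,T]\times D$, such that
\[
0\leq\theta_L\leq\chi(\rL)-\chi(\rb),\qquad0\leq\theta_R\leq\chi(\rb)-\chi(\rR).
\]
Outside $\Omega$, let $\theta$ equal $\theta_L(t,y)$ where $x\leq0$, equal $-\theta_R(t,y)$ where $x\geq\ell(y)$, and vanish off the cylinder above $D$. Then the backward process with potential $\chi(\varrho)$ satisfies
\[
\limsup_{N\to\infty}\frac1{N^d}\log\max_\eta\hE_\eta e^{B[\theta]}\leq\int_0^T\!\!\int_D(\Gamma_L+\Gamma_R)\dd y\dd t,
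\]
where $\Gamma_L:=\rL-\sr(\chi(\rL)-\theta_L)$ and $\Gamma_R:=\sr(\chi(\rR)+\theta_R)-\rR$.
\end{proposition}

\begin{corollary}\label{cor:upper}
There is $C=C(\Omega,\varrho)$ such that for every $\psi\in\Psi$, $T\geq1$, all large $N$, and every configuration $\eta$,
\[
\mu_{N,T}(\eta)\leq\nu_{\rb}(\eta)\exp\Big(-N^d\big(\cN_\psi(\pi_N)-C/T\big)\Big).
\]
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:upper} assuming Proposition \ref{prop:boundary}]
Let $g=\chi(\varrho)$. Let $\vartheta:v^\perp\to[0,1]$ be Lipschitz with compact support in $D$, such that $\{y\in D:\vartheta<1\}$ has measure at most $T^{-2}$. We move the level $r$ with velocity $1-2r$, by setting
\[
\psi_r(t,y,x):=\psi\Big(r,y,\frac{x+(2r-1)t}{\ell(y)}\Big),\qquad
\xi:=\vartheta\Big(\chi(\rR)+\int_{\rR}^{\rL}\psi_r\,\frac{\mathrm{d}r}{f(r)}\Big)+(1-\vartheta)g.
\]
Let $\widetilde\mu$ be the law at time $T$ of the original process started from $\nu_{\sr(\xi_T)}$. By Lemma \ref{lem:reversal} and \eqref{eq:balance},
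\begin{equation}\label{eq:FK}
\widetilde\mu(\eta)=\frac{e^{\langle\xi_0,\eta\rangle}}{Z(\xi_T)}\cdot e^{-\kappa_N[g]}\,\hE_\eta\exp\big(Y[\xi]+B[g-\xi]\big).
\end{equation}
At boundary rings, $g-\xi$ agrees up to $O(1/N)$ with the weight $\theta$ given by
\[
\theta_L=\vartheta\int_{\rR}^{\rL}\big(1-\psi_r(t,y,0)\big)\frac{\mathrm{d}r}{f(r)},\qquad\theta_R=\vartheta\int_{\rR}^{\rL}\psi_r(t,y,\ell)\frac{\mathrm{d}r}{f(r)}.
\]
Only $r>1/2$ contributes to $\theta_L$, and only $r<1/2$ to $\theta_R$, so Proposition \ref{prop:boundary} applies. Combine it with Corollary \ref{cor:bulk}, Remark \ref{rmk:negligible} and \eqref{eq:kappa}. The logarithm of the second factor in \eqref{eq:FK}, divided by $N^d$, is asymptotically at most
\begin{equation}\label{eq:three terms}
\cY_{-1}[\xi]+\int_0^T\!\!\int_D\big(\Gamma_L+\Gamma_R-(\rL-\rR)\big)\dd y\dd t,
\end{equation}
uniformly in $\eta$.

On every chord $\int(|\partial_t\xi|+|\partial_x\xi|)\dd x\leq C$. So the chords with $\vartheta<1$ contribute at most $C/T$ to \eqref{eq:three terms}. Consider a chord with $\vartheta=1$, and put $n_r(t):=\psi_r(t,y,0)-\psi_r(t,y,\ell)$. We have $\partial_t\psi_r=(2r-1)\partial_x\psi_r$ and $\partial_x\psi_r\leq0$, while $f(u)-(2r-1)u\leq(1-r)^2$ for every $u$. Hence
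\[
\int_0^\ell\max_u\big(u\,\partial_t\xi-f(u)\,\partial_x\xi\big)\dd x\leq\int_{\rR}^{\rL}(1-r)^2n_r\,\frac{\mathrm{d}r}{f(r)}.
\]
Next, $1/f$ is increasing on $[\rb,\rL]$. So $\Gamma_L$ is the least value of $\int k\dd r$ among functions $k:[\rb,\rL]\to[0,1]$ with $\int k/f\dd r=\theta_L$. With the symmetric statement for $\Gamma_R$, this gives
\[
\Gamma_L+\Gamma_R-(\rL-\rR)\leq-\int_{\rR}^{\rL}n_r\dd r.
\]
Finally, $(1-r)^2-f(r)=(1-r)(1-2r)$ and $(1-2r)n_r=\frac{\mathrm{d}}{\mathrm{d}t}\int_0^\ell\psi_r\dd x$. The chord therefore contributes to \eqref{eq:three terms} at most
\[
\int_{\rR}^{\rL}\int_0^\ell(1-r)\big(\psi_r(T,y,x)-\psi_r(0,y,x)\big)\dd x\,\frac{\mathrm{d}r}{f(r)}.
\]

On $\Omega$ we have $\psi_r(T,\cdot)=\one_{r<1/2}$ unless $|2r-1|T<\operatorname{diam}\Omega$. In particular $\xi_T$ is within $C/T$ of $\chi(\rb)$ in $L^1(\Omega)$. At the cost of a factor $e^{CN^d/T}$, we may thus replace $\widetilde\mu$ by $\mu_{N,T}$, $Z(\xi_T)$ by $Z(\chi(\rb))$, and $\psi_r(T,\cdot)$ by $\one_{r<1/2}$. Where $\vartheta=1$ we also have
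\[
\xi_0-\chi(\rb)=\int_{\rR}^{\rL}\big(\psi_r(0,\cdot)-\one_{r<1/2}\big)\frac{\mathrm{d}r}{f(r)}.
\]
Substituting into \eqref{eq:FK} proves the corollary.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boundary}}\label{sec:boundary proof}
\begin{proof}
Choose an open convex set $D'$ with closure in $D$, such that $\theta_L,\theta_R$ are supported in $[0,T]\times D'$. Let $\ell_0:=\frac13\inf_{D'}\ell$. By Remark \ref{rmk:negligible} we may freeze $\theta$ on short time intervals. By the Markov property it then suffices to treat the case where $\theta$ does not depend on time and $T\leq\ell_0/2$. We split the rest of the proof into two steps.

\medskip
\noindent\textbf{Step 1.} In this step we compare with a nearly packed system on
\[
\Omega':=\{(y,x):y\in D',\ 0<x<\ell_0\}.
\]
Let $K$ be large. Let $\vartheta:v^\perp\to[0,1]$ be Lipschitz with compact support in $D'$, and equal to $1$ on $\supp\theta_L$. Define
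\[
b:=\vartheta\,\big(\chi(\rL)-\theta_L\big)^++(1-\vartheta)K.
\]
Where $\theta_L>0$ we have $\rL>\rb\geq1/2$, and hence $\chi(\rL)-\theta_L\geq0$. Therefore $0\leq b\leq K$ and $b+\theta_L\geq\chi(\rL)$, with equality in the latter where $\theta_L>0$. With $\phi(s):=\min(e^Ks^+,1)$, define the rarefaction wave $\xi$ and the potential $g'$ by
\[
\xi(t,y,x):=b+\int_{\sr(b)}^{\sr(K)}\phi\big(x-(2r-1)t\big)\frac{\mathrm{d}r}{f(r)},\qquad g':=\xi+\theta_L\big(1-\phi(x)\big).
\]
Both are extended by $K$ for $y\notin D'$. They equal $K$ for $x\geq\ell_0$. For $x\leq0$ we have $\xi=b$ and $g'=b+\theta_L$, because every level $r$ in the integral is at least $1/2$.

Let $\eta'$ be the backward process on $\Omega'$ with potential $g'$. Start it from $\nu_{\sr(\xi_0)}$ and drive it by the clocks and marks of $\eta$. Let $B'$ be its functional $B[g'-\xi]$, and let $B_L$ be the part of the functional $B[\theta]$ of $\eta$ which involves $\theta_L$.

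Call a boundary ring of $\Omega'$ \emph{bad} if its outer site is occupied for $\eta$ and empty for $\eta'$, or if that site has $x\leq0$ and $\theta_L>0$ and its two values differ. Let $\mathcal{K}$ be the number of bad rings plus the number of initial holes of $\eta'$. Every discrepancy $\eta>\eta'$ in $\Omega'$ is present initially or is created at a bad ring. The difference $B_L-B'$ increases only at a bad ring or when such a discrepancy is removed. Hence
\[
B_L\leq B'+2\|\theta_L\|_\infty\,\mathcal{K}.
\]
At a bad ring the mark lies in a prescribed set of measure at most $e^{-K}+O(1/N)$. Initially, a site with $x\geq e^{-K}$ is empty with probability at most $e^{-K}$. So for any $\ep,M>0$, if $K$ and then $N$ are large, $\mathcal{K}\leq\ep N^d$ with probability at least $1-e^{-MN^d}$, uniformly in $\eta_0$.

By symmetry, the rest of $B[\theta]$ is controlled by a functional $B''$ of a nearly empty system on $\{y\in D',\ \ell-\ell_0<x<\ell\}$. The two auxiliary domains have disjoint closures, so $B'$ and $B''$ are independent for large $N$. By Remark \ref{rmk:negligible} and symmetry, it remains to prove
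\begin{equation}\label{eq:aux}
\limsup_{N\to\infty}\frac1{N^d}\log\hE e^{B'}\leq T\int_D\Gamma_L\dd y+|D|Ke^{-K}.
\end{equation}

\noindent\textbf{Step 2.} In this step we prove \eqref{eq:aux} by reversing time again. All quantities now refer to $\Omega'$. Put $\check\xi(t,\cdot)=\xi(T-t,\cdot)$. Reversing a trajectory turns $-Y[\xi]$ into $Y[\check\xi]$. So \eqref{eq:balance} and Lemma \ref{lem:reversal} give
\[
\hE e^{B'}=\frac1{Z(\xi_0)}\sum_\eta\hE_\eta\exp\big(\langle\xi_T,\eta_T\rangle-Y[\xi]+B[g']\big)
=e^{\kappa_N[g']}\cdot\frac{Z(\xi_T)}{Z(\xi_0)}\cdot\EE_{\nu_{\sr(\xi_T)}}e^{Y[\check\xi]}.
\]
We bound the contribution of one chord to the exponential rate of each of the three factors. All integrals in $r$ are over $[\sr(b),\sr(K)]$.

By \eqref{eq:kappa}, the first factor contributes
\[
T\big(\sr(b+\theta_L)-\sr(K)\big)=T\,\Gamma_L-T\int\mathrm{d}r.
\]
For the second factor, use $\phi(s)\leq\one_{s>0}$ and $\frac{\mathrm{d}}{\mathrm{d}r}\log(1+e^{\chi(r)})=r/f(r)$ to get
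\[
\log\big(1+e^{\xi_T}\big)\leq\log\big(1+e^K\big)-\int\one_{x\leq(2r-1)T}\,\frac{r\dd r}{f(r)}.
\]
Also $\xi_0\geq0$, and $\xi_0=K$ for $x\geq e^{-K}$. So this factor contributes at most
\[
-T\int(2r-1)r\,\frac{\mathrm{d}r}{f(r)}+Ke^{-K}.
\]
For the third factor we use Corollary \ref{cor:bulk}. Since $f(u)+(2r-1)u\leq r^2$ and $\phi'\geq0$, it contributes at most
\[
\int_0^T\!\!\int_0^{\ell_0}\max_u\big(-u\,\partial_t\xi+f(u)\,\partial_x\xi\big)\dd x\dd t\leq T\int r^2\,\frac{\mathrm{d}r}{f(r)}.
\]
As $r^2-(2r-1)r=f(r)$, the three integrals in $r$ cancel. This proves \eqref{eq:aux}, and letting $K\to\infty$ concludes the proof.
\end{proof}

\section{The lower bound}\label{sec:lower}
In this section we prove the following bound, which holds at every positive time.

\begin{proposition}\label{prop:lower}
For every $T>0$, every open $U\subset\cM$ and every $\rho_0\in U$,
\[
\liminf_{N\to\infty}\frac1{N^d}\log\mu_{N,T}(\pi_N\in U)\geq-I(\rho_0).
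\]
\end{proposition}

Since $I$ is continuous in $L^1$, we may assume that $\rho_0(y,x)=G(y,x/\ell(y))$ for a Lipschitz $G$ which, for some $\ep_0>0$, satisfies
\begin{equation}\label{eq:ends}
G(y,z)=0\ \text{ for }z\leq\ep_0,\qquad G(y,z)=1\ \text{ for }z\geq1-\ep_0.
\end{equation}
Section \ref{sec:one chord} constructs the auxiliary reservoirs on one chord, and Section \ref{sec:tilt} performs the change of measure.

\subsection{The fluctuation on one chord}\label{sec:one chord}
Fix $y\in D$ and drop it from the notation. For $r\in(0,1)$ and $t\in\RR$ define
\[
A(r):=\max_{X\in[0,\ell]}\int_0^X(1-r-\rho_0),\qquad\Pi_r(t,x):=(1-r)x+tf(r)-A(r).
\]
Thus $\Pi_r(0,\cdot)$ is the supporting line of slope $1-r$ below the height profile $\int_0^x\rho_0$. By \eqref{eq:ends}, every maximizer $X$ lies in $[\ep_0\ell,(1-\ep_0)\ell]$. Hence
\begin{equation}\label{eq:A slope}
\ep_0\ell\,(r'-r)\leq A(r)-A(r')\leq(1-\ep_0)\ell\,(r'-r)\quad\text{for }r<r'.
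\end{equation}
Define the convex functions
\[
k_L(t):=\max_{r\in[\rb,\rL]}\Pi_r(t,0),\qquad k_R(t):=\max_{r\in[\rR,\rb]}\Pi_r(t,\ell).
\]
We choose reservoirs whose currents lag slightly behind $k_L'$ and $k_R'$. For $\delta>0$ put
\[
a_L(t):=\frac{k_L(t)-k_L(t-\delta)}\delta-\delta,
\]
define $a_R$ from $k_R$ in the same way, and let
\begin{equation}\label{eq:alpha beta}
\alpha(t):=\min\Big(\rL,\ \tfrac12+\sqrt{\tfrac14-a_L(t)}\Big),\qquad\beta(t):=\max\Big(\rR,\ \tfrac12-\sqrt{\tfrac14-a_R(t)}\Big).
\end{equation}
The slopes of $k_L$ lie in $[f(\rL),f(\rb)]$. It follows that $\alpha$ is non-increasing with values in $[\rb,\rL]$, and that
\begin{equation}\label{eq:lag}
f(\alpha)=\max(f(\rL),a_L)\leq k_L'.
\end{equation}
Similarly $\beta$ is non-decreasing with values in $[\rR,\rb]$. Since $a_L,a_R\leq1/4-\delta$, both $\alpha$ and $\beta$ are locally Lipschitz in $(t,y)$. The inequality $\alpha(t)<\rL$ can hold only on the closed set
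\[
S_L:=\{t\in[0,T]:a_L(t)\geq f(\rL)\},
\]
and $S_L$ is empty if $\rL=\rb$.

Let $\rho(t,x)$ be the solution of \eqref{eq:burgers} with data $\rho_0,\alpha,\beta$. Let $\sh$ be its height function, so that $\partial_x\sh=\rho$, $\partial_t\sh=f(\rho)$ and $\sh(0,0)=0$.

\begin{lemma}\label{lem:chord}
There is $\gamma=\gamma(y)>0$, independent of $\delta$, such that the following statements and their symmetric versions hold whenever $\delta(T+1)<\gamma$.
\begin{enumerate}
\item[(1)] If $\rL>\rb$, then $\sh(t,0)\geq k_L(t)-\delta(T+1)$ for all $t\in[0,T]$.
\item[(2)] There is a Lipschitz $\varphi:[0,T]\times[0,\ell]\to[0,1]$ which equals $1$ at $t=0$, vanishes near $S_L\times\{0\}$, and almost everywhere satisfies
\[
-\partial_t\varphi+(1-u-\rho)\,\partial_x\varphi\leq0\quad\text{for all }u\geq\rho(t,x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rL=\rb$, take $\varphi=1$. Assume from now on that $\rL>\rb$, so that $\alpha\geq\rb\geq1/2$.

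\medskip
\noindent\textbf{Step 1.} In this step we bound $\sh(t,0)$ from above on $S_L$. Let $X$ attain the maximum in $A(\rL)$, and put $t_0:=X/(2\rL-1)$. For $r\in[\rb,\rL]$ we have $A(r)\geq A(\rL)+(\rL-r)X$, and so
\[
\Pi_r(t,0)-\Pi_{\rL}(t,0)\leq(\rL-r)\big(t(r+\rL-1)-X\big).
\]
Hence $k_L(t)=\Pi_{\rL}(t,0)$ and $\alpha(t)=\rL$ for $t\leq t_0$, and $S_L\subset(t_0,T]$. Put
\[
\Delta(t):=\int_{-\infty}^t\big(k_L'-f(\alpha)\big)\dd s.
\]
The integrand vanishes for $s<t_0$. By \eqref{eq:lag} it lies between $0$ and $k_L'(s)-k_L'(s-\delta)+\delta$. For $t\in S_L$ and $s\leq t$ it is at least $k_L'(s)-a_L(t)$, and we integrate this over $[t-\delta,t]$. We obtain
\begin{equation}\label{eq:Delta}
\Delta\leq\delta(T+1)\ \text{ on }[0,T],\qquad\Delta\geq\delta^2\ \text{ on }S_L.
\end{equation}

Suppose $S_L$ is non-empty. The function $\sh-\Pi_{\rL}$ vanishes at $(0,X)$. Its derivative in the direction $(1,1-2\rL)$ is $-(\rho-1+\rL)^2\leq0$. So $\sh(t_0,0)\leq k_L(t_0)$. By \eqref{eq:BLN}, $\partial_t\sh(t,0)\leq f(\alpha(t))$ for almost every $t$. Therefore
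\begin{equation}\label{eq:below}
\sh(t,0)\leq k_L(t)-\Delta(t)\leq k_L(t)-\delta^2\quad\text{for }t\in S_L.
\end{equation}

\noindent\textbf{Step 2.} In this step we show that the density is at least $1-r$ wherever $\sh$ lies below $\Pi_r$. We first choose a set of levels $\mathcal{R}$ and a time $t_*$.

If $\rR=\rb$, let $\mathcal{R}=[\rb,\rL]$, $\gamma=1$ and $t_*=T$. In this case $\beta=\rR\geq1/2$.

Otherwise $\rR<1/2=\rb<\rL$. Let
\[
s_0:=\min\Big(\rL-\tfrac12,\ \tfrac12-\rR,\ \frac{\ep_0\ell}{2T}\Big),\qquad\mathcal{R}:=[\tfrac12+s_0,\rL],\qquad\gamma:=\ep_0\ell s_0.
\]
Let $t_*$ be the largest time in $[0,T]$ up to which both $\sh(t,0)\geq k_L(t)-\gamma$ and $\sh(t,\ell)\geq k_R(t)-\gamma$. By \eqref{eq:A slope}, for $r\in\mathcal{R}$ and $t\leq t_*$,
\begin{equation}\label{eq:far end}
\sh(t,\ell)\geq\Pi_{1/2}(t,\ell)-\gamma\geq\Pi_r(t,\ell).
\end{equation}
Also by \eqref{eq:A slope}, $r\mapsto\Pi_r(t,0)$ is non-decreasing on $[\frac12,\frac12+s_0]$ for $t\in[0,T]$. So in both cases $k_L(t)=\max_{r\in\mathcal{R}}\Pi_r(t,0)$ on $[0,T]$.

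Fix $r\in\mathcal{R}$, and put $c=1-r$ and $W_r:=\sh-\Pi_r$. Almost everywhere,
\begin{equation}\label{eq:W}
\partial_xW_r=\rho-c,\qquad\partial_tW_r=(1-\rho-c)(\rho-c).
\end{equation}
Apply \eqref{eq:kruzhkov} to $\delta_\rho$, with $\sigma=-1$, the minus sign, and the test function $(t_*-t)^+\,W_r^-$. The initial term vanishes because $W_r(0,\cdot)\geq0$. The term at $x=0$ vanishes because $\alpha\geq c$. The term at $x=\ell$ vanishes because $\beta\geq c$ in the first case, and by \eqref{eq:far end} in the second. By \eqref{eq:W}, what remains is $-\iint_{t<t_*}(c-\rho)^+\,W_r^-\geq0$. Hence
\begin{equation}\label{eq:steep}
\rho\geq1-r\quad\text{almost everywhere on }\{W_r<0,\ t<t_*\}.
\end{equation}
By continuity in $r$, the exceptional set can be chosen independent of $r\in\mathcal{R}$. The same holds for the trace at $x=0$.

\medskip
\noindent\textbf{Step 3.} In this step we prove (1). Consider a typical $t<t_*$ with $\sh(t,0)<k_L(t)$. Choose $r\in\mathcal{R}$ with $k_L(t)=\Pi_r(t,0)$, so that $k_L'(t)=f(r)$. By \eqref{eq:steep} and \eqref{eq:BLN}, either $\rho(t,0)=\alpha(t)$ or $1-r\leq\rho(t,0)\leq1/2$. In view of \eqref{eq:lag}, $\partial_t\sh(t,0)\geq f(\alpha(t))$ in both cases. Since $\sh(0,0)\geq k_L(0)$, it follows that
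\[
\sh(t,0)\geq k_L(t)-\Delta(t)\geq k_L(t)-\delta(T+1)\quad\text{on }[0,t_*].
\]
If $\rR<\rb$, the symmetric bound holds at $x=\ell$. As $\delta(T+1)<\gamma$, continuity then forces $t_*=T$. This proves (1).

\medskip
\noindent\textbf{Step 4.} In this step we prove (2). Put
\[
W:=\min_{r\in\mathcal{R}}W_r,\qquad\varphi:=\min\big(1,(1+2W/\delta^2)^+\big).
\]
Then $\varphi=1$ at $t=0$, and $\varphi$ vanishes near $S_L\times\{0\}$ by \eqref{eq:below}. The gradient of $\varphi$ vanishes almost everywhere on $\{W\geq0\}$. At almost every other point it is a non-negative multiple of the gradient of a minimizing $W_r$. There $u\geq\rho\geq c=1-r$ by \eqref{eq:steep}, and \eqref{eq:W} gives
\[
-\partial_tW_r+(1-u-\rho)\,\partial_xW_r=(\rho-c)(c-u)\leq0.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:tilt}
\begin{proof}
Fix $\ep>0$. Let $\vartheta:v^\perp\to[0,1]$ be Lipschitz with compact support in $D$. Call a chord \emph{good} if $\vartheta(y)=1$ and $\delta(T+1)<\gamma(y)$. Choose $\vartheta$ and $\delta<\ep$ so that the other chords have measure at most $\ep$. With $z$ the projection of $x/\ell(y)$ onto $[0,1]$, and $\alpha,\beta$ as in \eqref{eq:alpha beta}, define the Lipschitz potential
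\[
g:=\chi(\varrho)+\vartheta\Big((1-z)\big(\chi(\alpha)-\chi(\rL)\big)+z\big(\chi(\beta)-\chi(\rR)\big)\Big).
\]
It is bounded independently of $\ep$. Below, $C$ may depend on $T$ but not on $\ep$.

Under $\PP$, let $\eta$ be the original process and let $\eta'$ be the forward process with potential $g(T-t,\cdot)$. Start both from the same configuration, with law $\nu_{\rb}$. Then $\eta_T$ has law $\mu_{N,T}$. Let $\zeta$ be the backward process with potential $g$ started from $\nu_{\rho_0}$. Define $\QQ_N$ by requiring that $\mathrm{d}\QQ_N/\mathrm{d}\PP$ be a function of the trajectory $\eta'$, and that under $\QQ_N$ this trajectory have the law of $(\zeta_{T-t})_t$. In particular $\eta'_T$ has law $\nu_{\rho_0}$ under $\QQ_N$.

\medskip
\noindent\textbf{Step 1.} In this step we show that
\begin{equation}\label{eq:cost}
\limsup_{N\to\infty}N^{-d}\Ent(\QQ_N\mid\PP)\leq I(\rho_0)+C\ep.
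\end{equation}
By Lemma \ref{lem:reversal},
\[
\Ent(\QQ_N\mid\PP)=\hE\Big[\log\frac{\nu_{\rho_0}(\zeta_0)}{\nu_{\rb}(\zeta_0)}+\langle\chi(\rb),\zeta_0-\zeta_T\rangle-B[g]\Big]+\kappa_N[g].
\]
We pass to the limit using Corollary \ref{cor:hydro}, \eqref{eq:kappa}, and conservation of mass on each chord. The chords which are not good contribute at most $C\ep$. A good chord contributes
\[
\int_0^\ell H(\rho_0\mid\rb)-\int_0^T\!\Big(\big(\chi(\alpha)-\chi(\rb)\big)\partial_t\sh(t,0)-(\alpha-\rb)\Big)\mathrm{d}t-\int_0^T\!\Big(\big(\chi(\rb)-\chi(\beta)\big)\partial_t\sh(t,\ell)-(\rb-\beta)\Big)\mathrm{d}t.
\]
For $r\in(\rb,\rL)$, the set $\{t\in[0,T]:\alpha(t)>r\}$ is an interval from $0$ to some $t_r$. By Lemma \ref{lem:chord}(1) and $k_L(t)\geq tf(r)-A(r)$, the second term, with its sign, equals
\[
\int_{\rb}^{\rL}\big(t_rf(r)-\sh(t_r,0)\big)\frac{\mathrm{d}r}{f(r)}\leq\int_{\rb}^{\rL}A(r)\,\frac{\mathrm{d}r}{f(r)}+C\delta.
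\]
Up to $C\delta$, this is the second term of \eqref{eq:levels}. By symmetry the third term is at most the third term of \eqref{eq:levels} plus $C\delta$. This proves \eqref{eq:cost}.

\medskip
\noindent\textbf{Step 2.} In this step we show that
\begin{equation}\label{eq:close}
\limsup_{N\to\infty}N^{-d}\,\EE_{\QQ_N}\sum_i|\eta_T(i)-\eta_T'(i)|\leq C\ep.
\end{equation}
By Step 1, Lemma \ref{lem:local} applies to $(\eta,\eta')$. By Corollary \ref{cor:hydro}, the Young measure of $\eta'$ at time $T-t$ is $\delta_{\rho(t,\cdot)}$. Along a further subsequence, let $m$ be the weak limit of the mean empirical density of $(\eta_T-\eta'_T)^+$.

We keep $t$ for the backward time. The reservoir density of $\eta$ exceeds that of $\eta'$ only where $x\leq0$, $\vartheta>0$ and $\alpha<\rL$. So every ring counted by $C[\cdot]$ lies within $O(1/N)$ of the closed set
\[
\Sigma:=\{(t,y,0):y\in\supp\vartheta,\ t\in S_L(y)\}.
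\]
There are no initial discrepancies. For Lipschitz $\varphi\geq0$ vanishing near $\Sigma$, inequality \eqref{eq:pair} applied to $\varphi(T-t,\cdot)$ therefore gives
\[
\int_\Omega m\,\varphi(0,\cdot)\leq\iiint(u-\rho)^+\big(-\partial_t\varphi+(1-u-\rho)\,\partial_x\varphi\big)\dd\ym_{T-t,w}\dd w\dd t.
\]
Since $\Sigma$ is closed, a function of $(t,x/\ell)$ which vanishes near the section of $\Sigma$ at $y$ also vanishes near the nearby sections. As in the proof of Lemma \ref{lem:kruzhkov}, the inequality thus holds separately on almost every chord, for all Lipschitz $\varphi\geq0$ vanishing near $S_L\times\{0\}$.

On a good chord, take $\varphi$ from Lemma \ref{lem:chord}(2). The right side is non-positive and $\varphi(0,\cdot)=1$, so $m=0$ on that chord. The discrepancies of the other sign are treated by symmetry. This proves \eqref{eq:close}.

\medskip
\noindent\textbf{Conclusion of the proof.} Under $\QQ_N$ the empirical density of $\eta_T'$ converges to $\rho_0$ in probability. Let $E_N$ be the event that the empirical density of $\eta_T$ lies in $U$. By \eqref{eq:close} and Markov's inequality, $\liminf_N\QQ_N(E_N)\geq1-C'\ep$, where $C'$ depends also on $U$ and $\rho_0$. The entropy inequality gives
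\[
\log\mu_{N,T}(\pi_N\in U)=\log\PP(E_N)\geq-\frac{\Ent(\QQ_N\mid\PP)+\log2}{\QQ_N(E_N)}.
\]
We conclude by using \eqref{eq:cost} and letting $\ep\to0$.
\end{proof}

\section{Proof of the large deviation principle}\label{sec:proof}
Fix a metric for the topology of $\cM$ which is dominated by the $L^1$ distance. Write $\mathcal{B}(\rho,\ep)$ for its open balls.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:levels} and the compactness of $\cM$, $I$ is a good convex rate function. Again by compactness, it suffices to show that for every $\rho\in\cM$,
\begin{equation}\label{eq:local LDP}
\lim_{\ep\to0}\limsup_{N\to\infty}\frac{\log\mu_N(\pi_N\in\mathcal{B}(\rho,\ep))}{N^d}\leq-I(\rho)\leq\lim_{\ep\to0}\liminf_{N\to\infty}\frac{\log\mu_N(\pi_N\in\mathcal{B}(\rho,\ep))}{N^d}.
\end{equation}
Fix $M>\sup I$. Apply Proposition \ref{prop:memory} to two copies started from $\mu_N$ and from $\nu_{\rb}$. For all large $T$, and then all large $N$,
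\begin{align}
\mu_N\big(\pi_N\in\mathcal{B}(\rho,\ep)\big)&\leq\mu_{N,T}\big(\pi_N\in\mathcal{B}(\rho,2\ep)\big)+e^{-MN^d},\label{eq:transfer up}\\
\mu_{N,T}\big(\pi_N\in\mathcal{B}(\rho,\ep)\big)&\leq\mu_N\big(\pi_N\in\mathcal{B}(\rho,2\ep)\big)+e^{-MN^d}.\label{eq:transfer down}
\end{align}
The second inequality in \eqref{eq:local LDP} follows from \eqref{eq:transfer down} and Proposition \ref{prop:lower}.

Under the product measure $\nu_{\rb}$, the empirical density satisfies the classical large deviation upper bound with rate function $\cS$; see \cite[Section 4.5]{DZ98}. Combine this with \eqref{eq:transfer up} and Corollary \ref{cor:upper}, and let $T\to\infty$. For each $\psi\in\Psi$ we get
\[
\limsup_{N\to\infty}\frac1{N^d}\log\mu_N\big(\pi_N\in\mathcal{B}(\rho,\ep)\big)\leq-\min\Big(M,\ \inf_{\mathcal{B}(\rho,3\ep)}\cS+\inf_{\mathcal{B}(\rho,3\ep)}\cN_\psi\Big).
\]
Since $\cS$ is lower semicontinuous and $\cN_\psi$ is continuous, the right side tends to $-\cS(\rho)-\cN_\psi(\rho)$ as $\ep\to0$. Optimizing over $\psi$ with Lemma \ref{lem:levels} gives the first inequality in \eqref{eq:local LDP}.
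\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Fix $\ep>0$. Choose Lipschitz functions $\varphi,\vartheta:v^\perp\to[0,1]$ with compact support in $D_0$, such that $\int_{D_0}(1-\varphi)\leq\ep$ and $\vartheta=1$ on $\supp\varphi$. The reservoir profile
\[
\varrho':=\vartheta\varrho+(1-\vartheta)/2
\]
satisfies \eqref{eq:fan}. Let $\mu_N'$ be the corresponding stationary measure. By Theorem \ref{thm:main} and the contraction principle, the restriction of $\pi_N$ to $\Omega_0$ satisfies the LDP under $\mu_N'$. Its rate function is uniformly within $C\ep$ of the claimed one.

Start the processes with reservoirs $\varrho$ and $\varrho'$ from the same configuration, with law $\mu_N$. Lemma \ref{lem:local} does not use \eqref{eq:fan}, and we apply it with the test function $\varphi(y)$. Then $C[\varphi]=0$ and the right side of \eqref{eq:pair} vanishes, for either order of the two processes. As in Corollary \ref{cor:bulk}, for any $T$ and $M$ and all large $N$, the two empirical densities at time $T$ are within $C\ep$ in $L^1(\Omega_0)$, except with probability $e^{-MN^d}$.

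Now apply Proposition \ref{prop:memory} to the second process. We obtain a coupling of $\mu_N$ and $\mu'_N$ under which the empirical densities are within $C\ep$ in $L^1(\Omega_0)$, except with probability $2e^{-MN^d}$. The bounds for balls transfer from $\mu_N'$ to $\mu_N$ as in \eqref{eq:transfer up} and \eqref{eq:transfer down}. Letting $\ep\to0$ concludes the proof.
\end{proof}

\end{document}
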